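\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,bm,booktabs}
\usepackage[font=footnotesize]{caption}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\thr}{\varphi}
\DeclareMathOperator{\opt}{OPT}

\title{The Nisan--Ronen Bound Holds with $2n-1$ Tasks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider deterministic truthful mechanisms that schedule $m$ tasks on $n$ selfish unrelated machines so as to minimize the makespan. Christodoulou, Koutsoupias and Kov\'acs [STOC'23] proved the Nisan--Ronen conjecture: the best approximation ratio tends to $n$ as the number of tasks grows. Their instances have a large number of tasks for every pair of machines. In contrast, the earlier lower bound of $2.755$ by Giannakopoulos, Hammerl and Po\c{c}as [SAGT'20] uses only $2n-1$ tasks. We show that with $2n-1$ tasks the best ratio is already \emph{exactly} $n$, for every $n$. More generally, we prove a lower bound of $\min\{n,(m+1)/2\}$ for all $n$ and $m$, so the best ratio is always $\Theta(\min\{n,m\})$. The proof is elementary and self-contained.
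\end{abstract}

\section{Introduction}\label{sec:intro}

In the scheduling problem of Nisan and Ronen~\cite{NR01}, $m$ tasks have to be assigned to $n$ unrelated machines, and only the machines know their own processing times. A mechanism asks for these times, assigns the tasks, and pays the machines in such a way that none of them gains by lying. Its objective is the makespan. The VCG mechanism, which gives each task to a machine that is fastest for it, has approximation ratio $\min\{n,m\}$. Nisan and Ronen proved a lower bound of $2$ and conjectured that no deterministic truthful mechanism has a ratio below $n$.

The lower bound was raised to $2.414$ by Christodoulou, Koutsoupias and Vidali~\cite{CKV09} and to $2.618$ by Koutsoupias and Vidali~\cite{KV13}. Giannakopoulos, Hammerl and Po\c{c}as~\cite{GHP20} then gave a construction with $n$ machines and $2n-1$ tasks whose bound tends to $2.755$. Dobzinski and Shaulker~\cite{DS20} refined it to get arbitrarily close to $3$, and they drew attention to the gaps that remain when there are few tasks. Christodoulou, Koutsoupias and Kov\'acs obtained $1+\sqrt{n-1}$ in~\cite{CKK21} and proved the conjecture in~\cite{CKK23}.

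The proof in~\cite{CKK23} places a very large number of tasks between every two machines and finds a hard substructure among them. The bound $n$ is reached in the limit, as this number grows. Two questions are thus left open. Is VCG exactly optimal for some finite number of tasks, when $n\geq3$? And can a mechanism do much better than VCG when there are only a few tasks per machine? We answer both.

Tight bounds had been known earlier for restricted classes of mechanisms, such as those with additive payments~\cite{NR01} and anonymous ones~\cite{ADL12}. For two machines, Dobzinski and Sundararajan~\cite{DS08} showed that a finite ratio forces a mechanism to treat the tasks independently; see also~\cite{CKV08}. Restricting the instances can help considerably. If the tasks are known to be the edges of a star whose vertices are the machines, then ratio $2$ is achievable~\cite{CKK21g}.

For randomized and fractional mechanisms, Anastasiadis et al.~\cite{ACKKS26} and Wang, Xu and Zhang~\cite{WXZ26} recently proved a lower bound of $(n+1)/2$, which is tight up to lower-order terms. These proofs also let the number of tasks grow without bound. The present paper concerns deterministic mechanisms only.

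\subsection{Our Results and Techniques}\label{sec:results}

Let $\rho^*(n,m)$ be the infimum of the approximation ratios of deterministic truthful mechanisms for $n$ machines and $m$ tasks. Our main result (Theorem~\ref{th:main}) is the lower bound in
\[
\min\Big\{n,\frac{m+1}{2}\Big\}\;\leq\;\rho^*(n,m)\;\leq\;\min\{n,m\}.
\]
In particular, $\rho^*(n,m)=n$ whenever $m\geq 2n-1$. For example, five tasks force ratio $3$ on three machines. Table~\ref{table:bounds} compares this with the bounds of~\cite{GHP20} for the same numbers of machines and tasks. For $m<2n-1$ our two bounds differ by a factor of less than $2$, and we do not determine the exact value.

\begin{table}[t]
\[
\begin{array}{l c c c c c c c c}
\toprule
\text{Machines} & 3 & 4 & 5 & 6 & 7 & 8 & \dots & n\\
\text{Tasks} & 5 & 7 & 9 & 11 & 13 & 15 & \dots & 2n-1\\
\midrule
\text{Giannakopoulos et al.} & 2.414 & 2.618 & 2.711 & 2.739 & 2.746 & 2.750 & \dots & <2.755\\
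\text{This paper} & 3 & 4 & 5 & 6 & 7 & 8 & \dots & n\\
\bottomrule
\end{array}
\]
\caption{Lower bounds for $n$ machines and $2n-1$ tasks, from~\cite{GHP20} and from Theorem~\ref{th:main}. The bottom line is matched by VCG. The same values are obtained in~\cite{CKK23} in the limit $m\to\infty$.}
\label{table:bounds}
\end{table}

Our hard instances are stars. Each leaf machine can process two tasks, and a root machine competes for all of them. We show that on such instances \emph{every} mechanism with a finite ratio offers the root prices that are additive, up to an error that is negligible on average. There is then no need to search a large instance for a good star.

Additivity is proved in two steps. First, a machine with a sufficiently small cost for a task almost always gets it, even when other tasks are so large that the approximation guarantee does not require this (Lemma~\ref{lem:small}). Second, we study three machines and two tasks. The first step yields an inclusion--exclusion identity between their allocations (Lemma~\ref{lem:identity}), and a counting argument shows that non-additive prices are incompatible with it (Lemma~\ref{lem:additive}). Both steps use instances in which three machines compete for one task, although no task of the hard instance has this form.

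Several ideas come from earlier work. Dummy tasks are from~\cite{CKV09}. From~\cite{CKK23} we take the use of stars, the random perturbations that avoid ties, and the idea of exchanging a root with a leaf. Our averaging argument is a discrete form of their use of Young's inequality, with roles assigned at random as in~\cite{WXZ26}. Part~3 of Lemma~\ref{lem:moves} is analogous to the \emph{zero-type irrelevance} of~\cite{ACKKS26} and the \emph{padding invariance} of~\cite{WXZ26}. Those papers obtain such a property for a new mechanism, by adding many tasks and averaging, whereas we prove it for the given mechanism. The two-machine case of Lemma~\ref{lem:default} is a version of the task independence of~\cite{DS08}. None of these results is assumed below.

\section{Notation and Preliminaries}\label{sec:prelims}

This section fixes the model and collects the consequences of truthfulness that we need (Lemma~\ref{lem:thr}).

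\subsection{Unrelated Machine Scheduling}

An instance is a \emph{cost matrix} $\bm t=(t_{if})\in\R_{\geq0}^{n\times m}$, where $t_{if}$ is the time that machine $i$ needs for task $f$. We write $\bm t_i$ for row $i$, $\bm t_{-i}$ for the other rows, and $t_i(S)=\sum_{f\in S}t_{if}$ for a set $S$ of tasks.

\begin{definition}[Mechanism]
A (deterministic) \emph{mechanism} maps each reported matrix $\bm t$ to a partition of the tasks into \emph{bundles} $A_1(\bm t),\dots,A_n(\bm t)$ and to payments $p_1(\bm t),\dots,p_n(\bm t)\in\R$.
\end{definition}

We make no assumption of continuity or measurability. All probability spaces below are finite.

\subsection{Truthfulness and Thresholds}

\begin{definition}[Truthful mechanism]
A mechanism is \emph{truthful} if, for all $i$, $\bm t$ and $\bm t'=(\bm t_i',\bm t_{-i})$,
\[
U_i(\bm t):=p_i(\bm t)-t_i(A_i(\bm t))\;\geq\;p_i(\bm t')-t_i(A_i(\bm t')).
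\]
\end{definition}

Fix a truthful mechanism, a machine $i$, and $\bm t_{-i}$. All reports that give $i$ the same bundle $S$ must give it the same payment, the \emph{price} $p(S)$. Set $p(S)=-\infty$ if there is no such report. Then $U_i(\bm t)=\max_S\,(p(S)-t_i(S))$. We call the maximizers \emph{optimal bundles}; $A_i(\bm t)$ is one of them.

All costs will lie in $[0,\Lambda]$ for a large number $\Lambda$, fixed in Section~\ref{sec:lower}. As a cost, the symbol $\infty$ always stands for $\Lambda$. Write $\bm t[if\gets x]$ for $\bm t$ with the entry $t_{if}$ replaced by $x$. The \emph{threshold} of machine $i$ for task $f$ is
\[
\thr_{if}(\bm t)=U_i(\bm t[if\gets0])-U_i(\bm t[if\gets\infty]).
\]
It does not depend on $t_{if}$.

\begin{lemma}\label{lem:thr}
Let $i$ be a machine and let $f\neq g$ be tasks.
\begin{enumerate}
\item Machine $i$ gets $f$ if $t_{if}<\thr_{if}(\bm t)$, and does not get $f$ if $t_{if}>\thr_{if}(\bm t)$.
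\item We have
\begin{equation}\label{eq:cross}
\thr_{if}(\bm t)=\thr_{if}(\bm t[ig\gets0])+\min\{t_{ig},\thr_{ig}(\bm t[if\gets\infty])\}-\min\{t_{ig},\thr_{ig}(\bm t[if\gets0])\}.
\end{equation}
In particular, $\thr_{if}$ is a monotone and $1$-Lipschitz function of $t_{ig}$.
\item Suppose that $i$ gets $g$ at $\bm t$ and $\bm t'$ arises by lowering $t_{ig}$, or that $i$ does not get $g$ at $\bm t$ and $\bm t'$ arises by raising $t_{ig}$. Then, at $\bm t$, machine $i$ gets $f$ if $t_{if}<\thr_{if}(\bm t')$, and does not get $f$ if $t_{if}>\thr_{if}(\bm t')$.
\end{enumerate}
\end{lemma}

\begin{proof}
As a function of $x=t_{if}$, the utility is $\max\{a-x,b\}$, where the first term comes from the bundles that contain $f$ and the second from the others. So $\thr_{if}$ is $a-b$ truncated to $[0,\Lambda]$. If $x<\thr_{if}$ then every optimal bundle contains $f$, and if $x>\thr_{if}$ then none does. This proves part~1. It also proves part~3, because there $A_i(\bm t)$ is still optimal at $\bm t'$. The same description, for task $g$, gives $U_i(\bm t)=U_i(\bm t[ig\gets0])-\min\{t_{ig},\thr_{ig}(\bm t)\}$. Applying this with $t_{if}=0$ and with $t_{if}=\infty$ and subtracting yields~\eqref{eq:cross}.
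\end{proof}

\subsection{Approximation ratio}

\begin{definition}
The \emph{makespan} of a partition $(A_1,\dots,A_n)$ is $\max_i t_i(A_i)$, and $\opt(\bm t)$ is the least makespan of any partition. A mechanism has \emph{approximation ratio} $\rho\geq1$ if its makespan is at most $\rho\opt(\bm t)$ on every instance $\bm t$.
\end{definition}

The makespan of VCG is at most $\sum_f\min_i t_{if}\leq\min\{n,m\}\opt(\bm t)$. Hence $\rho^*(n,m)\leq\min\{n,m\}$.

\section{Lower Bound}\label{sec:lower}

Fix $n,m\geq2$ and a truthful mechanism with finite ratio $\rho$. For $m=2n-1$, our hard instance will be close to the following matrix, with the rows in random order:
\[
\left[\begin{array}{cc|c|cc|c}
\psi_1&\psi_2&\cdots&\psi_{2n-3}&\psi_{2n-2}&N\\
s_1&N-s_1&\cdots&\infty&\infty&\infty\\
\vdots&\vdots&\ddots&\vdots&\vdots&\vdots\\
\infty&\infty&\cdots&s_{n-1}&N-s_{n-1}&\infty
\end{array}\right].
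\]
Here $s_1,\dots,s_{n-1}$ are uniform between $0$ and $N$, so the optimum is $N$. The first machine is the root, and $\psi_e$ is its threshold for task $e$ when it competes for $e$ alone. Each $\psi_e$ will be at least $N/2$ on average. If prices are additive, the root can take all the tasks together, for an expected load of about $nN$ or more.

We now fix the parameters. Let $N$ be a large integer, and put
\[
L=\lceil2\rho m\rceil\geq4,\qquad B=L^4N,\qquad \Lambda=L^2B.
\]
Constants hidden in $O(\cdot)$ depend only on $n$, $m$ and $\rho$. If every column has an entry at most $R$, then $\opt\leq mR$, so no task is assigned at a cost above $LR/2$. This has two consequences. First, no task is assigned at cost $\infty$ if every column has an entry at most $LB$; we use this without further comment. Second,
\begin{equation}\label{eq:range}
\thr_{if}(\bm t)\leq LR/2\quad\text{if every column has an entry at most $R$ other than $t_{if}$.}
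\end{equation}

Each position $(i,f)$ receives an \emph{offset} $\theta_{if}\in[0,1)$. Its \emph{grid values} are the numbers $s+\theta_{if}$ with \emph{index} $s\in\{1,\dots,B\}$. An interval of length $\lambda$ within $[0,B]$ contains at least $\lambda-2$ grid values of each position. In particular, it contains one if $\lambda>2$. A column is \emph{null} if it contains a zero. It is \emph{private} if one machine, its \emph{owner}, has a grid value and all others have cost $\infty$. A column is \emph{simple} if it is null or private.

\subsection{Small costs win}\label{sec:small}

In this subsection the offsets are independent and uniform on $\{0,\frac1q,\dots,\frac{q-1}{q}\}$, for a large integer $q$.

\begin{lemma}\label{lem:small}
For every integer $\kappa\geq0$ and all $\delta,\beta\in(0,1]$, there are $\eps=\eps(\kappa,\delta,\beta)\in(0,\delta)$ and $q_0=q_0(\kappa,\delta,\beta)$ such that the following holds for all $q\geq q_0$. Let $e$ be a task and $j$ a machine. Fix costs $t_{ie}\geq\delta$ for all $i\neq j$. For $\kappa$ other tasks, fix the owner and the index of a private column, and for all remaining tasks fix null columns. Then $\thr_{je}>\eps$ with probability at least $1-\beta$ over the offsets of the private columns.
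\end{lemma}

\begin{proof}
We use induction on $\kappa$. It suffices to find $\zeta\in(0,\delta)$ such that, at cost $t_{je}=\zeta$, machine $j$ gets $e$ with probability at least $1-\beta$; we can then take $\eps=\zeta/2$. For $\kappa=0$ take $\zeta=\delta/(2\rho)$. The makespan is then less than $\delta$, so $j$ gets $e$.

Let $\kappa\geq1$. Let $Y$ be the set of multiples of $\delta/2$ in $[0,L(B+1)/2]$, and put
\[
\beta'=\frac{\beta}{8n|Y|},\qquad \eta=\min\{\delta/8,\beta'\},\qquad \zeta=\eps(\kappa-1,\eta,\beta')<\eta.
\]
Let $q$ be at least $1/\eta$, $q_0(\kappa-1,\eta,\beta')$ and $q_0(\kappa-1,\zeta,\beta')$. Call an event \emph{likely} if it has probability at least $1-\beta'$. Set $t_{je}=\zeta$, and choose a private column $h$, with owner $\ell$ and random cost $b$. Machine $\ell$ gets $h$.

Suppose first that $\ell=j$. After lowering $b$ to $0$, it is likely by induction that $\thr_{je}>\zeta$. By Lemma~\ref{lem:thr}(3), $j$ then gets $e$ in the given instance, as required.

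So let $\ell\neq j$. If we set $t_{\ell h}=0$ and $t_{\ell e}=\eta$, then by induction it is likely that $j$ gets $e$, and so that $\thr_{\ell e}\leq\eta<\delta$. By Lemma~\ref{lem:thr}(3), it is therefore likely that $\ell$ does not get $e$ in the given instance.

It remains to consider a machine $i\notin\{j,\ell\}$. Write $(u,w;x,y)$ for the instance with
\[
t_{ie}=u,\qquad t_{\ell e}=w,\qquad t_{ih}=x,\qquad t_{\ell h}=y,
\]
and all other entries as before. The given instance is $(u_0,w_0;\infty,b)$, where $u_0,w_0\geq\delta$. In a threshold, a dot replaces the argument on which it does not depend. We claim that each of the following events is likely, for each $x\in Y$:
\begin{align*}
&\text{(a)}\quad \thr_{ie}(\cdot,w_0;0,b)\leq\eta, &&\text{(b)}\quad \thr_{\ell e}(u_0,\cdot\,;x+2\eta,0)\leq\eta,\\
&\text{(c)}\quad \thr_{ie}(\cdot,0;\infty,b+2\eta)\leq\eta, &&\text{(d)}\quad \thr_{\ell e}(0,\cdot\,;x,\infty)\leq\eta.
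\end{align*}
Condition on $b$. Column $h$ is null in $(\eta,w_0;0,b)$ and in $(u_0,\eta;x+2\eta,0)$. In each of these instances it is thus likely that $j$ gets $e$, which gives (a) and (b). For (c), consider $(\eta,0;\infty,b+2\eta)$, where $\ell$ gets $h$. All machines other than $\ell$ have cost at least $\zeta$ for $e$. After lowering $t_{\ell h}$ to $0$, the induction hypothesis for machine $\ell$, with $\zeta$ in place of $\delta$, makes $\thr_{\ell e}>0$ likely. By Lemma~\ref{lem:thr}(3), $\ell$ then gets $e$ at $(\eta,0;\infty,b+2\eta)$, so $i$ does not. This gives (c). The same argument at $(0,\eta;x,\infty)$, with $i$ and $\ell$ exchanged, gives (d).

Suppose that all these events occur and that $i$ gets $e$ in the given instance. Then $\thr_{ie}(\cdot,w_0;\infty,b)\geq u_0\geq\delta$. By~\eqref{eq:cross} and (a),
\[
\thr_{ih}(u_0,w_0;\cdot,b)-\thr_{ih}(0,w_0;\cdot,b)\geq\delta-\eta\geq7\delta/8.
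\]
Both thresholds are at most $L(B+1)/2$ by~\eqref{eq:range}. Hence some $x\in Y$ satisfies
\begin{equation}\label{eq:x}
\thr_{ih}(0,w_0;\cdot,b)<x\qquad\text{and}\qquad x+2\eta<\thr_{ih}(u_0,w_0;\cdot,b).
\end{equation}
Put $z=\thr_{\ell h}(0,0;x,\cdot)$. We show that $b$ is close to $z$. In all the instances used for this, $h$ goes to $i$ or to $\ell$.

By the first inequality in~\eqref{eq:x}, $\ell$ gets $h$ at $(0,w_0;x,b)$. So $\thr_{\ell h}(0,w_0;x,\cdot)\geq b$, and~\eqref{eq:cross} with (d) gives $z\geq b-\eta$.

By the second inequality, $i$ gets $h$ at $(u_0,w_0;x+2\eta,b)$, so $\thr_{\ell h}(u_0,w_0;x+2\eta,\cdot)\leq b$. By~\eqref{eq:cross} and (b),
\[
\thr_{\ell h}(u_0,0;x+2\eta,\cdot)\leq b+\eta.
\]
Thus $i$ gets $h$ at $(u_0,0;x+2\eta,b+2\eta)$, so $\thr_{ih}(u_0,0;\cdot,b+2\eta)\geq x+2\eta$. By~\eqref{eq:cross} and (c),
\[
\thr_{ih}(0,0;\cdot,b+2\eta)\geq x+\eta.
\]
Thus $i$ gets $h$ at $(0,0;x,b+2\eta)$, which gives $z\leq b+2\eta$.

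For fixed $i$ and $x$, the number $z$ does not depend on $b$. So $b\in[z-2\eta,z+\eta]$ has probability at most $3\eta+1/q\leq4\beta'$. There are at most $n|Y|$ pairs $(i,x)$, and we used at most $4n|Y|$ likely events. Hence $j$ fails to get $e$ with probability at most $8n|Y|\beta'=\beta$.
\end{proof}

Next we fix the offsets. Given numbers $\eps_0,\dots,\eps_n$, call an instance \emph{standard} if each entry is $0$, one of $\eps_0,\dots,\eps_n$, a grid value of its position, or $\infty$.

\begin{lemma}\label{lem:generic}
There are offsets and numbers $1>\eps_0>\eps_1>\dots>\eps_n>0$ such that every standard instance satisfies:
\begin{enumerate}
\item[\textup{(G1)}] If $t_{if}$ is a grid value, then $|t_{if}-\thr_{if}|>\eps_0$.
\item[\textup{(G2)}] If all columns other than $e$ are simple, and $t_{ie}\geq\eps_{j-1}$ for all $i\neq j$, then $\thr_{je}>\eps_j$.
\end{enumerate}
\end{lemma}

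\begin{proof}
A standard instance is described by choosing one of $B+n+3$ symbols for each position. So each of (G1) and (G2) consists of at most $P=nm(B+n+3)^{nm}$ conditions. Put $\eps_0=1/(10P)$ and $\eps_j=\min_{\kappa<m}\eps(\kappa,\eps_{j-1},1/(2P))$. Take $q\geq1/\eps_0$ at least as large as all the corresponding values of $q_0$.

Since $\thr_{if}$ does not depend on $\theta_{if}$, each condition in (G1) fails with probability at most $2\eps_0+1/q\leq3\eps_0$. Each condition in (G2) fails with probability at most $1/(2P)$, by Lemma~\ref{lem:small} applied conditionally on the offsets outside the private columns. The total is at most $\frac3{10}+\frac12<1$.
\end{proof}

These offsets and numbers stay fixed from now on. By (G1), no grid value in a standard instance is tied with its threshold.

\subsection{Two tasks at a time}\label{sec:slices}

A \emph{slice} is given by two tasks $e,g$, by two or three \emph{active} machines, and by fixed standard simple columns for all other tasks. We require the private ones among these columns to have index at most $N$. Inactive machines have cost $\infty$ for $e$ and $g$.

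An active machine $i$ has costs $u_i=t_{ie}$ and $v_i=t_{ig}$. Unless stated otherwise, each of these is $\eps_i$, a grid value, or $\infty$. We write $\eps$ for $\eps_i$, as the machine is always clear. Neither of the vectors $\bm u,\bm v$ is allowed to be $\infty$ everywhere. All statements about slices also hold with $e$ and $g$ exchanged.

\begin{lemma}\label{lem:moves}
Suppose that no entry of $\bm u$ is $\eps$. The following changes of $v_i$ do not affect whether the active machine $i$ gets $e$:
\begin{enumerate}
\item lowering $v_i$ if $i$ gets $g$, and raising $v_i$ if it does not;
\item replacing $v_i=\eps$ by $v_i=0$;
\item any change, provided that another machine has cost $\eps$ for $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is nothing to prove if $u_i=\infty$, or if all other entries of $\bm u$ are $\infty$. So let $u_i$ and some other entry of $\bm u$ be grid values. Part~1 follows from Lemma~\ref{lem:thr}(3) and (G1). Part~2 follows from (G1), since the threshold moves by at most $\eps_i<\eps_0$.

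For part~3, let $j$ be the highest-numbered machine other than $i$ with $v_j=\eps$. Set $v_i=\eps_0$, so that all machines other than $j$ have cost at least $\eps_{j-1}$ for $g$. We claim that $j$ gets $g$ if $u_i$ is replaced by $0$ or by $\infty$.

For $u_i=0$, column $e$ is null and (G2) applies. Let $u_i=\infty$. If $j$ gets $e$, lower $u_j$ to $0$. Otherwise the third active machine gets $e$, at a grid value, and we raise $u_j$ to $\infty$. Either way column $e$ becomes simple, so $\thr_{jg}>\eps_j$ by (G2). By Lemma~\ref{lem:thr}(3), $j$ got $g$ before this change, which proves the claim.

Hence $\thr_{ig}\leq\eps_0$ both for $u_i=0$ and for $u_i=\infty$. By~\eqref{eq:cross}, $\thr_{ie}$ is always within $\eps_0$ of its value at $v_i=0$. Now apply (G1) at $v_i=0$.
\end{proof}

\begin{lemma}\label{lem:default}
Fix grid values $u_i,u_j$ for two active machines. If there is a third active machine $k$, let $u_k=\infty$ and fix $v_k$. Then $e$ goes to the same machine, the \emph{default winner}, for all $(v_i,v_j)$ such that $v_i=\eps$, or $v_j=\eps$, or one of $i,j$ gets $g$. In particular, with only two active machines the winner of $e$ does not depend on $\bm v$.
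\end{lemma}

\begin{proof}
Task $e$ goes to $i$ or to $j$. By Lemma~\ref{lem:moves}(3), its winner at $(\eps,v_j)$ and at $(v_i,\eps)$ is the same as at $(\eps,\eps)$. If $i$ or $j$ gets $g$, then by Lemma~\ref{lem:moves}(1) that machine can lower its cost for $g$ to $\eps$ without changing the winner of $e$.
\end{proof}

Now consider a slice with three active machines $i,j,k$. For grid values $u_j$ and $v_k$, let machine $i$ face the following costs, where the columns are $e,g$ and the rows are $i,j,k$:
\begin{equation}\label{eq:path}
\begin{bmatrix}u_i&v_i\\ u_j&\infty\\ \infty&v_k\end{bmatrix}.
\end{equation}
Let $E_i(u_j,v_k)$ be the open interval between the thresholds of $i$ for $e$ at $v_i=0$ and at $v_i=\infty$. Its length measures how far the prices of $i$ are from being additive on $e$ and $g$.

\begin{lemma}\label{lem:additive}
In every slice with three active machines $i,j,k$, the average length of $E_i(u_j,v_k)$, over all grid values $u_j,v_k$ of index at most $N$, is $O(\sqrt N)$.
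\end{lemma}

The proof is in Section~\ref{sec:additive}. We first use the lemma to derive the lower bound.

\subsection{Main result}\label{sec:main}

\begin{theorem}\label{th:main}
Every deterministic truthful mechanism for $n$ unrelated machines and $m$ tasks has approximation ratio at least $\min\{n,(m+1)/2\}$. In particular, $\rho^*(n,m)=n$ for all $m\geq2n-1$.
\end{theorem}

\begin{proof}
The cases $n=1$ and $m=1$ are trivial. Fixing some columns to be zero everywhere leaves a truthful mechanism with ratio $\rho$ on the other tasks. We may therefore assume $2\leq m\leq2n-1$, and we have to show $\rho\geq(m+1)/2$.

Let $M$ be a positive integer and let $N$ be a multiple of $M$. Task $m$ is the \emph{dummy} task, and the others are \emph{proper}. Split the proper tasks into $\lceil(m-1)/2\rceil\leq n-1$ \emph{blocks}, all of size two except possibly one of size one. We draw an instance in which all columns are private, as follows.
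\begin{itemize}
\item Choose distinct machines uniformly at random: a \emph{root}, and an owner for each block.
\item The root owns the dummy task, with index $N$.
\item Independently for each block, the first task gets a uniform index $s\in\{1,\dots,N\}$. If there is a second task, draw $z$ uniformly from $\{1,\dots,N/M\}$, and give this task the index $s'\in\{1,\dots,N\}$ with $s+s'\equiv z\pmod N$.
\end{itemize}
The index of each proper task is uniform. Each vector of indices is at most $M^n$ times as likely as it would be under independent uniform indices. Also $s+s'\leq N+N/M$ in each block. So, whatever the root reports for the proper tasks,
\begin{equation}\label{eq:opt}
\opt\leq N+N/M+2.
\end{equation}
For a proper task $e$, let $\psi_e$ be the threshold of the root for $e$ in the instance drawn.

\medskip\noindent\textbf{Step 1: $\E[\psi_e]\geq N/2$.}
Let the root replace its cost for $e$ by a grid value with a fresh uniform index in $\{1,\dots,N\}$. Condition on the owners and indices of the other blocks, and on the unordered pair $\{i,j\}$ formed by the root and the owner of $e$.

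The dummy task and the other task in the block of $e$, if there is one, are each private to $i$ or to $j$. By Lemma~\ref{lem:default} with active machines $i,j$, we can change the index of such a column, or move it from one of these machines to the other, without changing the winner of $e$. So this winner is a function of the indices $(s_i,s_j)$ of $i$ and $j$ for $e$ alone. Whichever of the two machines is the root, $(s_i,s_j)$ is uniform on $\{1,\dots,N\}^2$. Hence the root gets $e$ with probability exactly $1/2$.

If the root gets $e$ with index $s$, then $s\leq\psi_e$. So the same probability is at most $\E[\psi_e]/N$.

\medskip\noindent\textbf{Step 2: the thresholds of the root are almost constant.}
For a set $S$ of proper tasks with $e\notin S$, let $\psi_e(S)$ be the threshold of the root for $e$ when its costs are $0$ on $S$ and $\infty$ on the other proper tasks. Thus $\psi_e(\emptyset)=\psi_e$. Let $\xi$ be the maximum of
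\begin{equation}\label{eq:second}
|\psi_e(S\cup\{g\})-\psi_e(S)|
\end{equation}
over all $S$ and all distinct proper tasks $e,g\notin S$. If $m=2$, let $\xi=0$.

The two thresholds in~\eqref{eq:second} belong to one slice. Its active machines are the root and the owners of $e$ and $g$, the columns in $S$ are null, and its other fixed columns are private. If $e$ and $g$ are in the same block, then by Lemmas~\ref{lem:moves}(2) and~\ref{lem:default} no grid value lies between the two thresholds. They are in $[0,B]$ by~\eqref{eq:range}, so~\eqref{eq:second} is at most $2$. If $e$ and $g$ are in different blocks, then by Lemma~\ref{lem:additive} the mean of~\eqref{eq:second} under independent uniform indices is $O(\sqrt N)$. Summing over $S,e,g$ gives
\[
\E[\xi]=O(M^n\sqrt N).
\]
Clearly $\psi_e(S)\geq\psi_e-m\xi$ for all $S$. By Lemma~\ref{lem:thr}(2), the threshold for $e$ is monotone in each of the root's other costs, so its minimum over a box is attained at a corner. It is therefore at least $\psi_e-m\xi$ for \emph{all} costs of the root in $[0,\Lambda]$ on the proper tasks.

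\medskip\noindent\textbf{Step 3: the hard instance.}
Let the root report $\max\{0,\psi_e-m\xi-1\}$ for each proper task $e$. By Step~2 it gets every proper task for which this cost is positive. It also gets the dummy task. By~\eqref{eq:opt},
\[
\rho\,(N+N/M+2)\;\geq\;N+\sum_{e=1}^{m-1}(\psi_e-m\xi-1).
\]
The expectation of the right-hand side is at least $\frac{m+1}{2}N-O(M^n\sqrt N)$. Divide by $N$, let $N\to\infty$, and then let $M\to\infty$. This gives $\rho\geq(m+1)/2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:additive}}\label{sec:additive}

Fix the slice and rename its active machines $1,2,3$. Throughout, $\{i,j,k\}=\{1,2,3\}$, and the subscript of a cost indicates the machine to which it belongs. Let $D_i$ be the set of vectors $\bm v$ of three grid values such that $i$ gets $g$ when $u_i=\eps$ and $u_j=u_k=\infty$. We first show that these sets are disjoint. We then show that prices far from additive would produce a point in two of them.

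\begin{lemma}\label{lem:identity}
The sets $D_1,D_2,D_3$ are pairwise disjoint. Moreover, fix a vector $\bm v$ of grid values, and let $X_i(\bm u)\in\{0,1\}$ indicate whether $i$ gets $g$. Then, for every grid value $u_1$,
\begin{equation}\label{eq:identity}
X_2(u_1,\eps,\infty)+X_3(u_1,\infty,\eps)=X_2(u_1,\infty,\infty)+X_3(u_1,\infty,\infty)=
\begin{cases}0&\text{if }\bm v\in D_1,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
The same holds after permuting the machines.
\end{lemma}

\begin{proof}
Let $u_1$ be a grid value or $\infty$. We have $X_1+X_2+X_3=1$ at every $\bm u$. Add these equations at
\[
(\eps,\infty,\infty),\quad(u_1,\eps,\infty),\quad(u_1,\infty,\eps),\quad(\eps,\eps,\eps),
\]
and subtract those at $(u_1,\eps,\eps)$, $(\eps,\infty,\eps)$ and $(\eps,\eps,\infty)$. By Lemma~\ref{lem:moves}(3), with the tasks exchanged, $X_i$ does not depend on the $i$-th coordinate when another coordinate is $\eps$. So all terms but three cancel in pairs, leaving
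\[
X_1(\eps,\infty,\infty)+X_2(u_1,\eps,\infty)+X_3(u_1,\infty,\eps)=1.
\]
For $u_1=\infty$ this gives disjointness, and for a grid value it evaluates the first sum in~\eqref{eq:identity}. For the second sum, note that machine $1$ gets $e$ at $(u_1,\infty,\infty)$. Hence $X_1(u_1,\infty,\infty)=X_1(\eps,\infty,\infty)$ by Lemma~\ref{lem:moves}(1).
\end{proof}

In the situation~\eqref{eq:path}, let $c_i(u_i,u_j,v_k)$ be the threshold of $i$ for $g$. Let $G_i(u_j,v_k)$ be the open interval between its values at $u_i=0$ and at $u_i=\infty$. By~\eqref{eq:cross},
\begin{equation}\label{eq:iso}
u_i\mapsto c_i(u_i,u_j,v_k)\quad\text{maps $E_i(u_j,v_k)$ isometrically onto $G_i(u_j,v_k)$.}
\end{equation}
If $u_j,v_k\leq R$ and $R\geq N+1$, then both intervals lie in $[0,LR/2]$ by~\eqref{eq:range}.

\begin{lemma}\label{lem:quadrant}
Let $u_i,u_j,v_i,v_j,v_k$ be grid values and let $u_k=\infty$.
\begin{enumerate}
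\item We have $u_i\in E_i(u_j,v_k)$ if and only if $u_j\in E_j(u_i,v_k)$. Likewise, $v_j\in G_j(u_i,v_k)$ if and only if $v_k\in G_k(u_i,v_j)$.
\end{enumerate}
Suppose now that $u_j\in E_j(u_i,v_k)$, and write $c_i=c_i(u_i,u_j,v_k)$ and $c_j=c_j(u_j,u_i,v_k)$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $v_j>c_j$, then $j$ does not get $g$.
\item If $v_j>c_j$ and $v_i<c_i$, then $i$ gets $g$.
\item If $v_j>c_j+3$, $v_i<c_i$ and $u_i,v_k\leq B/L$, then $j$ does not get $g$ even if $u_j$ is replaced by any other cost.
\end{enumerate}
\end{lemma}

\begin{proof}
Keep $\bm u$ and $v_k$ fixed, and vary the costs of $i$ and $j$ for $g$. Call such a pair of costs \emph{deviant} if $e$ does not go to the default winner of Lemma~\ref{lem:default}. At a deviant pair neither $i$ nor $j$ gets $g$. By Lemma~\ref{lem:moves}(1), the pair stays deviant when either coordinate is raised.

The pair $(\eps,\infty)$ is not deviant. By Lemma~\ref{lem:moves}(2), $u_i\in E_i(u_j,v_k)$ is thus equivalent to $(\infty,\infty)$ being deviant. This condition is symmetric in $i$ and $j$, which proves the first claim of part~1. The second claim follows by exchanging the tasks.

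Now let $(\infty,\infty)$ be deviant. At $(v_i,\infty)$, machine $i$ gets $g$ if $v_i<c_i$. If $v_i>c_i$, it does not, and it can raise $v_i$ to $\infty$ without changing the winner of $e$. So $(v_i,\infty)$ is deviant exactly when $v_i>c_i$. Similarly, $(\infty,v_j)$ is deviant exactly when $v_j>c_j$.

Let $v_j>c_j$, and suppose that $i$ does not get $g$ at $(v_i,v_j)$. Then $e$ has the same winner there as at $(\infty,v_j)$, so $(v_i,v_j)$ is deviant. Hence $j$ does not get $g$ either. Also $(v_i,\infty)$ is deviant, so $v_i>c_i$. This proves parts~2 and~3.

For part~4, let $a$ and $b$ be the thresholds of $j$ for $e$ when its cost for $g$ is $0$ and $\infty$, respectively, and $i$ reports $(u_i,\infty)$. They are the ends of $E_j(u_i,v_k)$. Let $a',b'$ be the corresponding thresholds when $i$ reports $(u_i,v_i)$. They lie in $[0,B]$ by~\eqref{eq:range}. Every grid value $w$ of $j$ for $e$ has two properties.
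\begin{itemize}
\item[(i)] $w<a$ if and only if $w<a'$. Indeed, both say that $j$ is the default winner when $w$ replaces $u_j$.
\item[(ii)] If $w$ is between $a'$ and $b'$, then it is between $a$ and $b$. Indeed, with $w$ in place of $u_j$ the pair $(v_i,\infty)$ is then deviant, and hence so is $(\infty,\infty)$.
\end{itemize}
Since $v_i<c_i$, the value $u_j$ itself is not between $a'$ and $b'$. By~\eqref{eq:cross}, when $i$ reports $(u_i,v_i)$, the threshold of $j$ for $g$ as a function of its cost $w$ for $e$ is
\[
\gamma(w)=\gamma(0)+\min\{w,b'\}-\min\{w,a'\}.
\]

\textbf{Case 1: $a<u_j<b$.} Then $u_j>a'$ by (i), so also $u_j>b'$. Hence $\max\gamma-\gamma(u_j)=\max\{0,a'-b'\}$. A grid value with $b'<w<a'$ would satisfy $w<a$ by (i) and $w>a$ by (ii). So there is none, and $a'-b'\leq2$.

\textbf{Case 2: $b<u_j<a$.} Then $u_j<a'$ and $u_j<b'$, so $\max\gamma-\gamma(u_j)=\max\{0,b'-a'\}$. A grid value with $a'<w<b'$ would satisfy $w>a$ by (i) and $w<a$ by (ii). So $b'-a'\leq2$.

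In both cases $\max\gamma\leq\gamma(u_j)+2$. Finally, $v_j-2$ is a grid value greater than $c_j$, so part~2 and (G1) give $\gamma(u_j)<v_j-2$. Hence $\max\gamma<v_j$.
\end{proof}

\begin{lemma}\label{lem:corner}
Let $u_i,u_j$ and the entries of $\bm v$ be grid values, with $u_j\in E_j(u_i,v_k)$ and $u_i,v_j,v_k\leq B/L$. Define $c_i,c_j$ as in Lemma~\ref{lem:quadrant}.
\begin{enumerate}
\item If $v_i>c_i$ and $v_j<c_j$, then $\bm v\notin D_i$.
\item Suppose that $v_i<c_i$ and $v_j>c_j+3$, and that $v_k$ lies in $G_k(u_i,v_j)$, more than $2$ above its lower end. Then $\bm v\in D_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $(i,j,k)=(1,2,3)$. In part~1, Lemma~\ref{lem:quadrant}(3) with machines $1$ and $2$ exchanged gives $X_2(u_1,u_2,\infty)=1$. The threshold of machine $2$ for $g$ is monotone in $u_2$. So $X_2(u_1,\eps,\infty)=1$ or $X_2(u_1,\infty,\infty)=1$, and~\eqref{eq:identity} gives $\bm v\notin D_1$.

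In part~2, both terms $X_2$ in~\eqref{eq:identity} vanish by Lemma~\ref{lem:quadrant}(4). By~\eqref{eq:iso}, the costs $u_3\in E_3(u_1,v_2)$ with $c_3(u_3,u_1,v_2)<v_3$ form an interval of length greater than $2$ within $[0,B]$. Choose a grid value $u_3$ in it. Lemma~\ref{lem:quadrant}(2) gives $X_3(u_1,\infty,u_3)=0$. By monotonicity again, one of the two terms $X_3$ in~\eqref{eq:identity} vanishes. So one of the two sums is $0$, and $\bm v\in D_1$.
\end{proof}

We now complete the proof of Lemma~\ref{lem:additive} by counting. Let $T$ be the set of triples $(u_1,v_2,v_3)$ of grid values such that $u_1,v_3$ have index at most $N$ and $v_2\in G_2(u_1,v_3)$. By~\eqref{eq:iso}, the lengths of the intervals $E_2(u_1,v_3)$ add up to at most $|T|+2N^2$. The names of the machines are arbitrary, so it suffices to prove
\[
|T|=O(N^{5/2}).
\]
Put $K=\sqrt N$, and recall that $B=O(N)$.

All costs chosen below are at most $L^3N=B/L$, as Lemmas~\ref{lem:quadrant} and~\ref{lem:corner} require. Indeed, $u_1,v_3\leq2N$, so $E_2(u_1,v_3)$ and $G_2(u_1,v_3)$ lie in $[0,LN]$. Then $E_3(u_1,v_2)$ and $G_3(u_1,v_2)$ lie in $[0,L^2N/2]$. For $u_2\in E_2(u_1,v_3)$ and $u_3\in E_3(u_1,v_2)$, the intervals $G_1(u_2,v_3)$ and $G_1(u_3,v_2)$ lie in $[0,L^3N/4]$. The values of $v_1$ that we use exceed this last bound by at most $4$.

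\medskip\noindent\textbf{Step 1: discarding triples.}
By Lemma~\ref{lem:quadrant}(1), every triple in $T$ also has $v_3\in G_3(u_1,v_2)$. Discard the triples in which $v_2$ is within $10$ of an end of $G_2(u_1,v_3)$, or $v_3$ is within $10$ of an end of $G_3(u_1,v_2)$. There are $O(N^2)$ of them.

Fix $u_1$ and $v_3$. Let $w\in G_2(u_1,v_3)$ be a grid value of machine $2$ for $g$, at distance greater than $5$ from both ends. By~\eqref{eq:iso}, there is a unique grid value $u_2(w)\in E_2(u_1,v_3)$ with
\[
w<c_2(u_2(w),u_1,v_3)\leq w+1,
\]
and $w\mapsto u_2(w)$ is injective. Put $x(w)=c_1(u_1,u_2(w),v_3)$.

If $w$ is at distance greater than $10$ from both ends, then
\begin{equation}\label{eq:mono}
x(w)-x(w-5)\geq-2.
\end{equation}
Otherwise, choose a grid value $v_1$ with $x(w)<v_1<x(w-5)$, and let $\bm v=(v_1,w,v_3)$. By Lemma~\ref{lem:quadrant}(3), machine $2$ gets $g$ at $\bm u=(u_1,u_2(w),\infty)$. But by Lemma~\ref{lem:quadrant}(4), applied to $u_2(w-5)$, it does not get $g$ for any value of its cost for $e$. This contradiction proves~\eqref{eq:mono}.

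The sum of the differences in~\eqref{eq:mono} over all such $w$ telescopes, and is at most $5B$. Since there are at most $B$ of them, at most $7B/K$ exceed $K$. Discard the triples with $x(v_2)-x(v_2-5)>K$.

Exchanging machines $2$ and $3$, define $u_3(w)$ and $y(w)=c_1(u_1,u_3(w),v_2)$ in the same way, for fixed $u_1$ and $v_2$. Discard the triples with $y(v_3)-y(v_3-5)>K$. In total we have discarded $O(N^2+N^3/K)$ triples.

\medskip\noindent\textbf{Step 2: extending a triple.}
Consider a remaining triple, and write
\[
u_2=u_2(v_2),\qquad u_3=u_3(v_3),\qquad x=x(v_2),\qquad y=y(v_3).
\]
Let $d$ be the threshold of machine $1$ for $g$ when $\bm u=(\eps,\infty,\infty)$ and the other costs for $g$ are $v_2,v_3$. For a grid value $v_1$, we have $(v_1,v_2,v_3)\in D_1$ exactly when $v_1<d$.

By Lemma~\ref{lem:corner}(1), no grid value satisfies $x<v_1<d$. By Lemma~\ref{lem:corner}(2), applied to $u_2(v_2-5)$, none satisfies $d<v_1<x(v_2-5)$. Hence
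\[
x(v_2-5)-2\leq d\leq x+2.
\]
As the triple was not discarded, $x\in[d-2,d+K+2]$. By symmetry $y$ lies in the same interval, so $|x-y|\leq K+4$. Let $v_1$ be the grid value with $3<v_1-\max\{x,y\}\leq4$. Then
\begin{equation}\label{eq:v1}
3<v_1-x\leq K+8\qquad\text{and}\qquad 3<v_1-y\leq K+8.
\end{equation}

\medskip\noindent\textbf{Step 3: counting the remaining triples.}
For the vector $\bm v=(v_1,v_2,v_3)$ of Step~2, consider two statements:
\begin{itemize}
\item[(A)] $v_3$ lies in $G_3(u_2,v_1)$, more than $2$ above its lower end;
\item[(B)] $v_2$ lies in $G_2(u_3,v_1)$, more than $2$ above its lower end.
\end{itemize}
By Lemma~\ref{lem:quadrant}(1), $u_1\in E_1(u_2,v_3)$. Moreover, $v_2<c_2(u_2,u_1,v_3)$ and $v_1>c_1(u_1,u_2,v_3)+3$. So (A) implies $\bm v\in D_2$, by Lemma~\ref{lem:corner}(2) with $(i,j,k)=(2,1,3)$. In the same way, (B) implies $\bm v\in D_3$. As $D_2$ and $D_3$ are disjoint, one of (A) and (B) fails.

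We count the triples for which (A) fails; the count for (B) is symmetric. A triple is determined by $(u_1,u_2,v_3)$. For fixed $u_2$ and $v_3$, the map $u_1\mapsto x$ is an isometry into $G_1(u_2,v_3)$ by~\eqref{eq:iso}. So only $O(K)$ values of $u_1$ put $x$ in any given interval of length $K+8$.

\textbf{Case 1: $v_3\notin G_3(u_2,v_1)$.} Then $v_1\notin G_1(u_2,v_3)$ by Lemma~\ref{lem:quadrant}(1). By~\eqref{eq:v1}, $x$ is within $K+8$ of the upper end of $G_1(u_2,v_3)$. There are $O(N^2)$ choices of $(u_2,v_3)$, each with $O(K)$ choices of $u_1$.

\textbf{Case 2: $v_3$ is within $2$ of the lower end of $G_3(u_2,v_1)$.} There are $O(N^2)$ such choices of $(u_2,v_1,v_3)$. For each, \eqref{eq:v1} leaves $O(K)$ choices of $u_1$.

Altogether $|T|=O(N^2+N^3/K+KN^2)=O(N^{5/2})$, which proves Lemma~\ref{lem:additive}. \qed

\end{document}
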